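\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setenumerate{label=(\roman*),topsep=2pt,itemsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\oo}{\mathfrak o}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
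\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hocolim}{\operatornamewithlimits{hocolim}}

\title{Contact homology as a framed $E_2$-algebra over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct integral virtual fundamental chains, in all dimensions, on the moduli spaces of contact homology. The construction works for arbitrary families of broken exact cobordisms, and it depends on a contractible space of choices. It lifts contact homology to a functor of $\infty$-categories from exact symplectic cobordisms to framed $E_2$-algebras over $\Z$. This proves Pardon's conjecture on non-equivariant contact homology, and shows that contact chains form a derived local system over the classifying space of the contactomorphism group.
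\end{abstract}

Contact homology was introduced by Eliashberg--Givental--Hofer \cite{EGH}. Pardon's construction of it \cite[Theorem 1.1]{P19} assigns rational numbers to moduli spaces of virtual dimension zero in four settings: a symplectization, a cobordism, a path of cobordisms, and the stretching of one neck. These numbers make the \emph{homology} of the contact algebra a functor. In \cite[\S1.8]{P19}, Pardon conjectures that the algebra lifts to a framed $E_2$-algebra generated by all Reeb orbits, and he expects it to form a derived local system over $B\Cont(Y,\xi)$. He also leaves open the existence of a natural lift to $\Z$ and of homotopies which respect the product.

We strengthen Pardon's theorem, for exact cobordisms, so as to answer these four questions together. Rational counts are replaced by integral chains on spaces of framed configurations, the four settings by families with any number of parameters and necks, and the non-empty sets of choices by contractible spaces with a strictly associative composition.

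Three observations make this possible. First, a building with one marked positive end has no automorphisms. Second, chains built from \emph{families} of singular simplices over the parameter space can be multiplied over that space. This gives the compatibility with fiber products which is left open in \cite[\S2.1]{P19}. Third, if obstruction coordinates are indexed by finite sets and each coordinate carries its own cochain on the parameter space, then one needs neither averaging nor a commutative model for cochains.

\begin{remark}[Earlier work]
Bao--Honda \cite{BH} give another construction of rational contact homology. Ishikawa \cite{Is} constructs symplectic field theory in characteristic zero, including homotopies for one-parameter families, and handles fiber products by continuous families of perturbations. Chaidez \cite{Chaidez} obtains invariance results for linearization without algebra homotopies. Ekholm--Oancea \cite{EO} study Hamiltonian analogues of the contact algebra. For hypertight forms, Hutchings--Nelson \cite{HN} construct non-equivariant and integral equivariant cylindrical theories, while Chanda \cite{Chanda} shows that the classical cylindrical complex is not invariant over $\Z$. The work closest to ours in its use of higher-dimensional moduli spaces is that of Chanda--Hirschi \cite{CH}, who construct a flow category and, below an action bound, bimodules for cobordisms. They leave invariance and the multiplicative structure to future work.
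\end{remark}

\begin{remark}[Sources of the method]
The analysis comes from \cite{BEHWZ} and \cite{P19}. We use it for larger parameter spaces than those written out there, and we explain in \S\ref{s:compact} and \S\ref{s:gluing} why the proofs apply. The deformation to the normal cone and the local-to-global argument of \S\ref{s:vfc} are adapted from \cite{P16}; see also Abouzaid \cite{Ab}. Homotopy colimits over finite sets and injections go back to B\"okstedt, and their use as a substitute for commutative cochains is due to Richter--Sagave \cite{RS}. Broken cobordisms are organized by the Boardman--Vogt construction \cite{BV}.
\end{remark}

\section{Statement of results}

\subsection{Conventions}

Complexes are $\Z/2$-graded, with Koszul signs, and most carry a $\Z$-grading as well. Chains $C_\bullet$ and cochains $C^\bullet$ are normalized. Chains are multiplied by the shuffle map, which is associative and commutative. Contact manifolds are closed, co-oriented, and of one fixed dimension. Numbered references to \cite{P19} follow its version of February 2019.

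A Reeb orbit $\gamma$ has an action $a(\gamma)$, a multiplicity $d_\gamma$, a fixed basepoint, and an orientation line $\oo_\gamma$ on which $\Z/d_\gamma$ acts \cite[\S2.13]{P19}. Bad orbits are allowed throughout. Let $\ell_\gamma$ be the tensor product of $\oo_\gamma$ with the standard free resolution of $\Z$ over $\Z[\Z/d_\gamma]$. For a tuple $\Gamma=(\gamma_1,\dots,\gamma_k)$, $k\geq0$, put $a(\Gamma)=\sum a(\gamma_i)$, $\oo_\Gamma=\bigotimes\oo_{\gamma_i}$ and $\ell_\Gamma=\bigotimes\ell_{\gamma_i}$. Let $\Aut\Gamma$ be the group generated by $\prod\Z/d_{\gamma_i}$ and the permutations preserving $\Gamma$.

Let $F$ be the framed Fulton--MacPherson operad, a model for framed little disks \cite{KSV,Sa}. Thus $F(k)$ is the product of $(S^1)^k$ with the compactified space of configurations of $k$ points in $\C$ modulo translation and positive scaling. We have $F(1)=S^1$ and $F(0)=\ast$, and composition with $F(0)$ forgets a point. Regarding $\Z/d_\gamma$ as a group of rotations gives a free action of $\Aut\Gamma$ on $F(k)$.

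\subsection{(I) The differential}

\textbf{Setup I} is that of \cite{P19}: a manifold $Y$ with a non-degenerate contact form $\lambda$ and a compatible almost complex structure $J$ on $\xi=\ker\lambda$. We denote the triple by $Y$.

In \S\ref{s:complexes} we define a simplicial dg operad $P_\bullet$ over $\Z$, independent of $Y$. The operad $P=P_0$ is $\Sigma$-cofibrant and is joined to $C_\bullet(F)$ by quasi-isomorphisms of $\Sigma$-cofibrant operads. The maps $P\to P_n$ are quasi-isomorphisms, and $P(1)$ contains the rotations as invertible elements. Put
\begin{equation}\label{e:A}
A_n(Y)=\bigoplus_{[\Gamma]}\bigl(P_n(k)\otimes\ell_\Gamma\bigr)_{\Aut\Gamma},\qquad A(Y)=A_0(Y),
\end{equation}
where the sum is over unordered tuples. This is the $P_n$-algebra generated by the $\ell_\gamma$, subject only to the relation that $\Z/d_\gamma\subset P_n(1)$ acts on $\ell_\gamma$ through its module structure. For the internal differential $\partial$, the summand $[\Gamma]$ has homology $H_\bullet(F(k)/\Aut\Gamma;\oo_\Gamma)$. So $A(Y)$ is a cofibrant model of the almost free algebra in Pardon's conjecture.

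Let $\Mbar(\gamma;\Gamma)$ be the compactified moduli space of genus zero buildings from $\gamma$ to $\Gamma$, with asymptotic markers. The domain of a building defines a map $\Mbar(\gamma;\Gamma)\to F(k)$ (\S\ref{s:domain}). The differential of $A(Y)$ will be $\partial$ plus the images of the virtual fundamental chains under these maps.

\subsection{(II) Families of broken cobordisms}

Let $B=\Delta^n$. A \emph{family of cobordisms} from $Y^+$ to $Y^-$ over $B$ is a manifold $\hat X$ with ends $[0,\infty)\times Y^+$ and $(-\infty,0]\times Y^-$ of precompact complement, together with Liouville forms and tame almost complex structures depending continuously on $b\in B$ in the $C^\infty$ topology. On a neighborhood of the ends these must equal $(e^{s+c(b)}\lambda^+,\hat J^+)$ and $(e^s\lambda^-,\hat J^-)$, for a given continuous function $c$. An isomorphism is a continuous family of diffeomorphisms which preserves these data and is the identity near the ends.

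An automorphism is an isometry fixing an open subset of each component, so it is trivial. We may therefore work with isomorphism classes. Two composable families can be glued along a neck $[0,t]\times Y$, after rescaling the upper Liouville form.

\textbf{Setup II} consists of a \emph{broken family}
\[
\cX=(X^1,t_1,X^2,\dots,t_{N-1},X^N).
\]
Here $X^j$ is a family from $Y^{j-1}$ to $Y^j$, with $Y^0=Y^+$ and $Y^N=Y^-$, and the neck lengths $t_j:B\to[0,\infty]$ are continuous. If $t_j\equiv0$, we identify $\cX$ with the shorter sequence in which $X^j$ and $X^{j+1}$ have been glued. We write $\cX\cX'$ for the juxtaposition of composable broken families with neck length $\infty$. The exact cases of Setups II--IV of \cite{P19} have $N\leq2$ and $n\leq1$.

\subsection{Main result}

\begin{theorem}\label{t:main}
There are simplicial sets $\Theta(Y)$ for $Y$ as in Setup I, and $\Theta(\cX)=\Theta(\cX;\theta^+,\theta^-)$ for $\cX$ as in Setup II and vertices $\theta^\pm\in\Theta(Y^\pm)$, with the following properties.
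\begin{enumerate}
\item Each is a contractible Kan complex. The simplicial set $\Theta(\cX)$ is functorial under pullback along maps $[n']\to[n]$.
\item A vertex $\theta\in\Theta(Y)$ determines differentials $D$ on the $P_n$-algebras $A_n(Y)$, compatible with simplicial operators. For $\cX$ over $\Delta^n$, an $n$-simplex $\mu\in\Theta(\cX)$ determines a map of dg $P_n$-algebras
\[
\Phi_\mu:A_n(Y^+,\theta^+)\to A_n(Y^-,\theta^-),
\]
also compatible with simplicial operators.
\item There are strictly associative compositions $\Theta(\cX;\theta^0,\theta^1)\times\Theta(\cX';\theta^1,\theta^2)\to\Theta(\cX\cX';\theta^0,\theta^2)$, compatible with pullback, and $\Phi_{\mu'\circ\mu}=\Phi_{\mu'}\Phi_\mu$.
\item The component of $D-\partial$ or $\Phi_\mu$ from $\ell_\gamma$ to the summand $[\Gamma]$ vanishes if $\Mbar(\gamma;\Gamma)$ is empty. Suppose $n=0$ and the part of $\Mbar(\gamma;\Gamma)$ of some index is regular and has no boundary. Then the corresponding component represents the image in $H_\bullet(F(k)/\Aut\Gamma;\oo_\Gamma)$ of the ordinary fundamental class of that part modulo $\Aut\Gamma$.
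\item The maps $A(Y,\theta)\to A_n(Y,\theta)$ are quasi-isomorphisms. So is $\Phi_\mu$ for the trivial cobordism $[0,1]\times Y$ with its cylindrical structure, for any $\theta^\pm$ and $\mu$.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{s:theta}.

\subsection{The contact homology functor}\label{s:functor}

Let $\cC$ be the non-unital simplicial category whose objects are as in Setup I and whose $n$-simplices of morphisms are families of cobordisms over $\Delta^n$, composed with neck length zero. Its morphism spaces are the classifying spaces of exact cobordisms. Shrinking the cylinder shows that composition with a trivial cobordism is homotopic to the identity; that is, trivial cobordisms are \emph{quasi-units}.

By Harpaz \cite{Ha}, a non-unital $\infty$-category with quasi-units underlies an essentially unique $\infty$-category, and the same holds for functors preserving quasi-units. Let $\Cob$ be the $\infty$-category so obtained from $\cC$. Tame almost complex structures and truncations of the ends are contractible choices, so its homotopy category is the exact cobordism category of \cite[\S1.7]{P19}.

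Let $\Alg$ be the $\infty$-category of framed $E_2$-algebras in $\Z/2$-graded complexes, namely the localization of dg $P$-algebras at quasi-isomorphisms. It does not depend on the $\Sigma$-cofibrant model $P$ \cite[Theorem 12.5.A]{Fr}.

\begin{theorem}\label{t:functor}
There is a functor of $\infty$-categories $\mathbf A:\Cob\to\Alg$ whose value on $Y$ is equivalent to $(A(Y,\theta),D)$ for every $\theta$.
\end{theorem}

\begin{proof}
Let $W\cC$ be the non-unital simplicial category of broken families under juxtaposition. Setting all neck lengths to zero is a functor $W\cC\to\cC$. A contraction of $[0,\infty]$ to $0$ makes it a deformation retraction on morphism spaces.

Let $\tilde\cC$ have objects $(Y,\theta)$, and let its $n$-simplices of morphisms be the pairs $(\cX,\mu)$ with $\cX$ over $\Delta^n$ and $\mu\in\Theta(\cX)_n$. Its morphism spaces are the diagonals of the bisimplicial sets $(n,q)\mapsto\bigsqcup_{\cX\in W\cC_n}\Theta(\cX)_q$. By Theorem \ref{t:main}(i), the functor $\tilde\cC\to W\cC$ is surjective on objects and a weak equivalence on morphism spaces.

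Adjoin formal identities to $\tilde\cC$. Any simplicial category is the localization of its Grothendieck construction \cite[2.5]{DK}, \cite{BK}. This is the ordinary category of pairs $(x,n)$, in which a morphism $(x,n)\to(x',n')$ is a map $\phi:[n']\to[n]$ together with an $n'$-simplex $f$ of $\Hom(x,x')$. One inverts the morphisms for which $f$ is an identity. The assignments $(x,n)\mapsto A_n(x)$ and $(\phi,f)\mapsto\Phi_f\phi^*$ define a functor to dg $P$-algebras, which by Theorem \ref{t:main}(v) inverts these morphisms.

We obtain a non-unital functor $\tilde\cC\to\Alg$. It sends a quasi-unit to an idempotent which is invertible, again by (v), hence to a quasi-unit. Harpaz's theorem now gives $\mathbf A$.
\end{proof}

The map $F\to\ast$ induces a base change functor from $\Alg$ to $E_\infty$-algebras over $\Z$, and from there to commutative dg algebras over $\Q$. The next result, proved in \S\ref{s:compare}, shows that $\mathbf A$ lifts Pardon's invariant.

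\begin{theorem}\label{t:compare}
The base change of $\mathbf A(Y)$ to commutative dg algebras over $\Q$ is equivalent to the algebra $CC_\bullet(Y,\xi)_{\lambda,J,\theta}$ of \cite{P19}, for each of the choices $\theta$ allowed there. On homology, the base change of $\mathbf A$ is the contact homology functor of \cite{P19}.
\end{theorem}

\subsection{Applications and extensions}

By Theorem \ref{t:functor}, the space of exact cobordisms maps to the derived space of algebra maps. In particular, deformation equivalent cobordisms induce maps which are homotopic as maps of algebras. The same holds after base change, for the integral $E_\infty$-algebra and for the rational contact algebra.

\begin{corollary}
The algebra $\mathbf A(Y)$ extends to a functor $B\Cont(Y,\xi)\to\Alg$. In particular, $CC_\bullet(Y,\xi)$ is a derived local system of commutative algebras over $B\Cont(Y,\xi)$.
\end{corollary}

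\begin{proof}
Let $\mathcal G\subset\cC(Y,Y)$ be the simplicial semigroup of cobordisms in which every Liouville trajectory joins the two ends. Holonomy is a homomorphism from $\mathcal G$ to the singular complex of $\Cont(Y,\xi)$. A family in $\mathcal G$ is determined by its holonomy, a sufficiently large function $c$, and a tame almost complex structure which is standard near the ends. So holonomy is a trivial Kan fibration. The inclusion of $\mathcal G$ preserves quasi-units, and hence gives a functor $B\Cont(Y,\xi)\to\Cob$.
\end{proof}

\begin{example}
For $Y=S^1$ all orbits $\gamma_d$ are even, so the differential of $CC_\bullet$ vanishes. The space $\Mbar(\gamma_2;\gamma_1,\gamma_1)$ consists of the maps $z\mapsto(z-z_1)(z-z_2)$ to $\C^*$. These are regular, and they form a circle parametrized by $\arg(z_1-z_2)$. By Theorem \ref{t:main}(iv), $D\gamma_2$ represents a class of infinite order in $H_1(F(2)/\mathfrak S_2)$. So the lift records curves which the counts do not.
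\end{example}

We make no claim for non-exact cobordisms, where nodes obstruct the map to $F(k)$. Nor do we construct a coherent symmetric monoidal structure on $\mathbf A$.

\section{Moduli spaces of pseudo-holomorphic curves}

We treat both setups together, taking $B$ to be a point in Setup I.

\subsection{Buildings}

In Setup II, an index $j$ is a \emph{level} at $b\in B$ if $j\in\{0,N\}$ or $t_j(b)=\infty$. It is \emph{permanent} if it is a level at every $b$. Between consecutive levels lies one glued cobordism.

Buildings are defined as in \cite[\S2.3]{P19}. They are indexed by rooted trees whose edges carry Reeb orbits in the levels, with the input in level $0$ and the outputs in level $N$. Each vertex carries a genus zero curve with one positive puncture, mapping either to one of the cobordisms or, modulo translation, to the symplectization of a level. Interior edges carry matching isomorphisms of tangent circles, and external edges carry asymptotic markers. Stable means having finitely many automorphisms. By exactness the domains have no nodes.

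Let $\Mbar=\Mbar(\gamma;\Gamma)$ be the set of stable buildings over all $b\in B$, with numbered outputs, in all homotopy classes. Moving markers and renumbering gives an action of $\Z/d_\gamma\times\Aut\Gamma$.

The \emph{codimension} of a building is its number of symplectization vertices, less one in Setup I. The \emph{boundary} $\partial\Mbar$ consists in Setup I of the buildings of positive codimension, and in Setup II of those with a symplectization vertex in level $0$ or $N$. The \emph{index} is the Fredholm index of \cite[\S2.12]{P19}, at fixed $b$. It is locally constant, and additive under concatenation.

\subsection{Local models}

Let $p$ be a building over $b$. In Setup I, its space $G_p$ of gluing parameters consists of numbers $h_e\geq0$ for the interior edges $e$. In Setup II it consists of a point $b'$ near $b$, numbers $h_e\geq0$ for the interior edges, and numbers $h_v\geq0$ for the symplectization vertices of levels $j<N$. These must satisfy
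\begin{equation}\label{e:relation}
h_v=h_eh_{v'}\qquad\text{for each interior edge }v\xrightarrow{e}v'\text{ of level }j<N.
\end{equation}
Here $h_v$ means $e^{-t_j(b')}$ if $v$ is a cobordism vertex, and $h_{v'}$ means $1$ if $v'$ is a cobordism vertex.

Thus $-\log h_e$ is the vertical distance between the ends of $e$, and $-\log h_v$ is the height of $v$ above the next cobordism. We only consider $G_p$ near its base point, where $b'=b$ and all $h$ vanish. Each parameter determines the combinatorial type of a glued building, and this stratifies the fibers of $G_p\to B$. The Gromov topology on $\Mbar$ is defined from $G_p$ by \cite[Definition 2.23]{P19}.

\begin{lemma}\label{l:G}
\begin{enumerate}
\item Over $B$, the space $G_p$ is locally $B\times[0,\infty)^a\times\R^c$. The boundary types form the boundary of the fiber.
\item The closure of each stratum of a fiber is a manifold with boundary, whose interior is that stratum.
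\item On each open stratum of a fiber, the heights of the symplectization vertices of $p$ are coordinates (modulo a common translation in Setup I). The resulting orientations all come from one orientation of $[0,\infty)^a\times\R^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Setup I is immediate. In Setup II we follow \cite[\S3.2]{P19}. For a symplectization vertex $v'$ with incoming edge $e$, put $y_{v'}=-h_{v'}$ if $v'$ is the root, $y_{v'}=h_e$ if $v'$ has level $N$, and $y_{v'}=h_e-h_{v'}$ otherwise. The map $(h_e,h_{v'})\mapsto(h_eh_{v'},h_e-h_{v'})$ is a homeomorphism $[0,\infty)^2\to[0,\infty)\times\R$. Solving \eqref{e:relation} from the root downwards shows that $b'$ and the $y_{v'}$ are coordinates. The first two kinds range over half-lines and the third over $\R$. A half-line coordinate vanishes exactly when a symplectization vertex survives in level $0$ or $N$. This proves (i).

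On an open stratum, $y_{v'}$ depends only on the heights of $v'$ and its parent, and it is strictly increasing in the former. This proves (iii). Finally, a closed stratum is a product, over the vertices of the glued tree, of local models for one symplectization or one cobordism. So (ii) follows from \cite[Lemmas 3.5 and 3.6]{P19}.
\end{proof}

A stratum $\sigma$ whose type has symplectization vertices $V_s$ has the orientation line
\[
\oo_\sigma=(\oo_\R^\vee)^{\otimes V_s}\otimes\oo_\gamma\otimes\oo_\Gamma^\vee
\]
of \cite[\S2.13]{P19}. The factor at $v$ accounts for translation of the height $s_v$. We write $\iota_v$ for contraction on the left with $ds_v$. These operators are odd and anticommute.

\subsection{Compactness}\label{s:compact}

Rescale the Liouville forms on the compact pieces so that they match along the $Y^j$, and extend them translation invariantly over necks and ends. Stokes' theorem gives $a(\Gamma)\leq Ca(\gamma)$, with $C$ independent of $b$, and it bounds the Hofer energy. So for each $\gamma$ only finitely many $\Gamma$ occur.

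The space $\Mbar(\gamma;\Gamma)$ is compact by \cite[Theorems 10.1--10.3]{BEHWZ}, used as in \cite[\S2.10]{P19}. To see that this covers our families, pass to a subsequence along which $b$ converges. The almost complex structures then converge in $C^\infty$, and each neck length converges in $[0,\infty]$. The argument of \cite{BEHWZ} analyzes each lengthening neck separately, so it applies to finitely many of them. The space is Hausdorff by the proof of \cite[Lemma 2.26]{P19}.

Order tuples by $\Gamma\prec\Gamma'$ if $a(\Gamma)<a(\Gamma')$, or if the actions agree and $\Gamma$ is longer. A curve in a symplectization with $\int d\lambda=0$ is a branched cover of a trivial cylinder. Hence in Setup I,
\begin{equation}\label{e:order}
\Mbar(\gamma;\Gamma)\neq\varnothing\quad\Longrightarrow\quad\Gamma\prec(\gamma),\text{ and }a(\gamma_i)<a(\gamma)\text{ for all }i.
\end{equation}

\subsection{The domain of a building}\label{s:domain}

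The input marker identifies the domain of the root with $\C$, up to translation and positive scaling. The matching isomorphisms then do the same for every other vertex.

\begin{lemma}\label{l:free}
Stable buildings have no automorphisms, and $\Aut\Gamma$ acts freely on $\Mbar(\gamma;\Gamma)$.
\end{lemma}

\begin{proof}
Consider an automorphism which is allowed to permute outputs and move their markers. By stability it has finite order. On the root it has the form $z\mapsto az+b$ with $a>0$, so it is the identity. It therefore fixes the punctures of the root and their tangent circles, and the argument continues down the tree.
\end{proof}

The negative punctures form a nested configuration in $\C$, and the output markers are angles. Deleting branches without outputs, and then contracting vertices with a single child, gives a point of $F(k)$. This \emph{domain map} is equivariant and takes concatenation to operadic composition.

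The domain map is continuous. Under Gromov convergence the domains converge in Deligne--Mumford space after adding marked points, the markers converge, and the twisting angles of necks converge to the matching isomorphisms; see \cite[Definition 2.23 and the proof of Lemma 5.12]{P19}. Forgetting marked points is continuous on $F$. All of this applies equally to the thickened buildings below.

\section{Implicit atlases}

We use the thickened moduli spaces of \cite[\S3]{P19}, organized so that one set of charts serves all the moduli spaces of a given setup.

\subsection{Charts}

A \emph{thickening datum} $\alpha$ on $Y$ is as in \cite[Definition 3.9]{P19}. It consists of integers $k_\alpha,r_\alpha\geq0$ with $k_\alpha+r_\alpha\geq2$, a representation $E_\alpha=\R^{n_\alpha}$ of $\mathfrak S_{r_\alpha}$, an $\R$-invariant codimension two submanifold with boundary $D_\alpha\subset\hat Y$, and an equivariant linear map $\nu_\alpha$. The map $\nu_\alpha$ sends $E_\alpha$ to $\R$-invariant inhomogeneous terms on $\hat Y\times\overline{\mathcal C}_{0,1+k_\alpha+r_\alpha}$ which vanish near the nodes and punctures. We require $n_\alpha\geq1$.

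A thickening datum on a broken family consists of such data on every $Y^j$, together with submanifolds and inhomogeneous terms on every $\hat X^j$ which vary continuously with $b$. The latter must agree with the $\R$-invariant data outside a compact set, and near the whole of each end adjacent to a non-permanent index. They then descend to all the glued cobordisms.

A \emph{chart} in Setup I is a thickening datum. A chart in Setup II is a thickening datum on a specified permanent level, or on the part of $\cX$ between two specified permanent levels. Charts pull back along maps of simplices. Charts of $Y^\pm$ are charts of $\cX$, and charts of $\cX$ or $\cX'$ are charts of $\cX\cX'$.

An \emph{$\alpha$-marking} of a building of smooth maps is a choice of connected sub-building lying in the part where $\alpha$ is defined, with its input in the top level of that part and $k_\alpha$ numbered outputs in the bottom level. We require that it be transverse to $D_\alpha$ in the sense of \cite[Definition 3.17(iii)]{P19}, with $r_\alpha$ intersection points which stabilize its domain. A numbering of these points is part of the marking. A marking defines the inhomogeneous term $\nu_\alpha$ on the sub-building, and we extend it by zero.

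\subsection{Thickened moduli spaces}

Let $I$ be a finite set indexing charts $\alpha_i$, with repetitions allowed, and put $E_I=\bigoplus E_{\alpha_i}$. Let $\Mbar_I$ be the space of stable buildings with smooth domains, equipped with an $\alpha_i$-marking and a vector $s_i\in E_{\alpha_i}$ for each $i$, which satisfy
\[
\Bigl(du+\sum_i\nu_{\alpha_i}(s_i)\Bigr)^{0,1}=0.
\]
A point is \emph{regular} if the linearization, including variations of the $s_i$ but not of $b$, is surjective. If $s_i=0$ for $i\notin I_0$, we call the point \emph{$I_0$-regular} when its image in $\Mbar_{I_0}$ is regular. This condition is preserved by enlarging $I_0$.

For a marked building $p$, let $G_p^I\subset G_p$ be the closed set of parameters for which the marked sub-buildings persist. It is cut out by setting $h_e=0$ on their external edges, and $h_v=0$ on their symplectization vertices in the bottom level of the chart. These conditions involve only permanent levels, so $G_p^I$ is again a product over $B$.

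In the Gromov topology on $\Mbar_I$, nearby buildings have parameters in $G^I_p$ and carry the transported markings. Transversality to $D_\alpha$ is an open condition. Hence forgetting a marking with $s_i=0$ is a local homeomorphism onto the locus where that sub-building persists. For a marking of the entire building, it is simply a local homeomorphism.

\begin{proposition}\label{p:cover}
Every $p\in\Mbar$ has a marking of the entire building, by a single chart, for which it is regular.
\end{proposition}

\begin{proof}
This is the argument of \cite[Propositions 3.26 and 3.28]{P19}. We only have to respect the condition on the ends.

Consider a vertex with unstable domain. If its curve meets the interior of a compact piece, it is immersed at some point there. Otherwise it lies in a cylindrical region and does not cover a trivial cylinder, so its derivative projects injectively to $\xi$ at some point. Put small transverse disks through a few such points, using $\R$-invariant ones in the second case, and extend the latter slightly into the adjacent compact pieces. By Sard's theorem a generic such $D_\alpha$ gives a marking.

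The cokernel is spanned by smooth sections supported away from the punctures. The tangent bundles of the targets are spanned by finitely many vector fields which are $\R$-invariant near all ends and match across necks. Multiplying these by forms on the universal curve realizes the required sections. Finally, induce the resulting space up to a representation of $\mathfrak S_{r_\alpha}$, and take the datum to be independent of $b$.
\end{proof}

\subsection{Local structure}

\begin{theorem}\label{t:glue}
Let $p\in\Mbar$ carry an $I$-marking for which it is $I_0$-regular. Then a neighborhood of $p$ in $\Mbar_I$ consists of regular points, and is homeomorphic to a neighborhood of the base point in
\[
G_p^I\times E_{I\setminus I_0}\times\R^\kappa,
\]
where $\kappa$ is the index plus $\dim E_{I_0}$ minus the number of symplectization vertices of $p$. The homeomorphism commutes with the maps to $B$ and $E_{I\setminus I_0}$, and it preserves combinatorial types. The orientation line of the stratum $\sigma$ in a fiber is canonically $\oo_\sigma\otimes\oo_{E_I}$. This identification is the one given by the heights on $G^I_p$, by $E_{I\setminus I_0}$, and by the identification of $\R^\kappa$ with the kernel of the linearized operator at $p$ modulo translations.
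\end{theorem}

\begin{proof}
See \S\ref{s:gluing}.
\end{proof}

\section{Virtual fundamental cycles}\label{s:vfc}

\subsection{Virtual simplices}

Fix $(\gamma;\Gamma)$ and a finite set $S$. A \emph{label} on $S$ is a finite set $I$ of \emph{slots}. Each slot is a chart $\alpha_i$ together with an injection $\{1,\dots,n_{\alpha_i}\}\to S$, and the images of these injections must be disjoint. A vector $e\in\R^S$ thus has components $e_i\in E_{\alpha_i}$; its other coordinates are called \emph{free}. Put
\[
Z_{I,S}=\bigl\{(\rho,e,x)\in[0,\infty)^I\times\R^S\times\Mbar_I\ \bigm|\ s_i(x)=\rho_ie_i,\ \ x\text{ is }(\supp\rho)\text{-regular}\bigr\}.
\]
The closed subset $\{e=0\}$ maps continuously to $\Mbar$. For $K\subset\Mbar$, the \emph{points over $K$} are the points of $\{e=0\}$ which map to $K$.

A \emph{virtual $l$-simplex} over an open set $U\subset B$ is a label $I$ together with a continuous map $U\times\Delta^l\to Z_{I,S}$ over $U$, of constant index. If $\rho_i\equiv0$, we identify it with the virtual simplex obtained by deleting the slot $i$ and its marking, the coordinates of the slot becoming free. Virtual simplices form a presheaf of simplicial sets on $B$. Take normalized chains, divide by the simplices which miss $\{e=0\}$, tensor with $\oo_{\R^S}^\vee$, and sheafify. The result is a complex of sheaves $\cV(S)$. We give an $l$-simplex the degree $l-|S|-\text{index}$ and the parity $l-|S|$.

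Let $\I$ be the category of finite sets and injections, and $\I^+$ the full subcategory of non-empty sets. Both have contractible nerves. Crossing with the chain $[-1,1]$ in each new free coordinate makes $\cV$ a functor on $\I$. Homotopy colimits will mean normalized bar constructions.

Simplices of boundary buildings span a subcomplex $\cV^\partial$. When $B$ is a point, simplices of buildings of codimension at least $j$ span a subcomplex $\cV^j$. The \emph{top degree} is $\delta=-1$ in Setup I and $\delta=0$ in Setup II.

\subsection{Local homology}

The stalk $\cV(S)_b$ is spanned by germs at $b$ of virtual simplices. Each germ has a \emph{central} simplex, its restriction to $b$. For compact $K\subset\Mbar_b$, let $\cV(S)_K$ be the quotient of the stalk by the germs whose central simplex misses the points over $K$. Since simplices are compact, $K=\Mbar_b$ gives back the stalk. Put $\cV_K=\hocolim_{\I^+}\cV(S)_K$.

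Barycentric subdivision acts on germs, so the usual proofs of excision and of the Mayer--Vietoris sequence apply to them.

\begin{lemma}\label{l:trivial}
Let $\Lambda$ be a convex subset of a Euclidean space, $Z$ a space over $B\times\Lambda$, and $\zeta$ a section over $\{b\}\times\Lambda$ with closed image. Suppose that near each point of $\zeta$, the pair $(Z,\zeta)$ is homeomorphic over $B\times\Lambda$ to $(B\times\Lambda\times Q,\{b\}\times\Lambda\times\{q\})$ for some pointed space $(Q,q)$. Then for every $\rho\in\Lambda$ the maps
\[
C^{\mathrm{germ}}_\bullet(Z,Z\setminus\zeta)\longrightarrow C_\bullet(Z_b,Z_b\setminus\zeta)\longleftarrow C_\bullet(Z_{b,\rho},Z_{b,\rho}\setminus\zeta)
\]
are quasi-isomorphisms. The first complex is formed from germs at $b$ of families of simplices over $B$.
\end{lemma}

\begin{proof}
Over a small convex open subset of $\Lambda$, excision reduces us to a product. There the first map is a homotopy equivalence by radial contraction of $B$ to $b$, and the second by contraction of the convex set. By Mayer--Vietoris, the first map is a quasi-isomorphism over all of $\Lambda$, and the middle complex computes the homology of $\Lambda$ with coefficients in the locally constant system formed by the complexes on the right. As $\Lambda$ is contractible, the lemma follows.
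\end{proof}

\begin{proposition}\label{p:local}
Let $p\in\Mbar_b$, let $\alpha$ be a chart with a marking as in Proposition \ref{p:cover}, and let $O$ be a small neighborhood of $p$ in $(\Mbar_\alpha)_b$.
\begin{enumerate}
\item Restriction from $B$ to $\{b\}$ is a quasi-isomorphism on $\cV_p$.
\item If $B$ is a point, then $x\mapsto(\rho,e,x)=(1,s_\alpha(x),x)$ induces a quasi-isomorphism
\[
C_\bullet(O,O\setminus p)\otimes\oo_{E_\alpha}^\vee\to\cV_p.
\]
\end{enumerate}
The same holds for $\cV^\partial$, and (ii) holds for $\cV^j$, with $O$ replaced by the corresponding closed subset.
\end{proposition}

\begin{proof}
The argument is the same in each case. Filter $\cV(S)_p$ by the number of slots which cannot be deleted. The associated graded is the sum, over labels $I$, of the total cofibers of the cubes
\[
I\supset I'\longmapsto C(I,I').
\]
Here $C(I,I')$ is the complex of germs in $Z_{I,S}\cap\{\rho_{I'}=0\}$ relative to the complement of the points over $p$. These points form a disjoint union, over the finitely many $I$-markings of $p$, of the sets
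\[
\Lambda=\{\rho\mid\rho_{I'}=0,\ p\text{ is }(\supp\rho)\text{-regular}\}.
\]
Each $\Lambda$ is convex, and is open in $\{\rho_{I'}=0\}$.

Let $\rho^0\in\Lambda$ have support $I_0$, and apply Theorem \ref{t:glue} to $I_0\subset I$. Near $\rho^0$, the equations $s_i=\rho_ie_i$ determine $e_i$ for $i\in I_0$, and they determine the $E_{I\setminus I_0}$ coordinate of $x$. So $\rho$, the coordinates $G_p^I\times\R^\kappa$, and the remaining components of $e$ form a local product structure over $B\times\Lambda$. Excision and Lemma \ref{l:trivial} give:
\begin{quote}
$(*)$\quad Up to quasi-isomorphism, $C(I,I')$ is a direct sum over the markings of $p$. The summand of a marking vanishes if $\Lambda$ is empty. Otherwise it is the local chain complex of the fiber over $(b,\rho)$, for any $\rho\in\Lambda$.
\end{quote}

Let $S_0=\{1,\dots,n_\alpha\}$. Define $\cU(S)$ in the same way as $\cV(S\sqcup S_0)_p$, with two changes. Every label contains a distinguished slot $0$, with chart $\alpha$ and coordinates $S_0$, which is never deleted. Also, we remove the closed set of points over $p$ at which the marking of slot $0$ is not the chosen one. Let $\cU'(S)\subset\cU(S)$ be the part where $\rho_0\equiv0$. Taking homotopy colimits over $\I^+$, and using the functor $S\mapsto S\sqcup S_0$, gives maps
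\[
\cU'\longrightarrow\cU\longrightarrow\cV_p.
\]
The filtration by the number of other slots, and the statement $(*)$, apply to these complexes too. We show in three steps that the second map is a quasi-isomorphism.

\emph{Step 1: the composite is a quasi-isomorphism.} Let $\cU''(S)$ be $\cU'(S)$ with the coordinates $S_0$ omitted, so that only the marking of slot $0$ remains. Forgetting this marking is a local homeomorphism which is bijective on the points over $p$. By $(*)$, the map $\cU''(S)\to\cV(S)_p$ is a quasi-isomorphism. So is the map $\cU''(S)\to\cU'(S)$ given by crossing with a cube, by the K\"unneth theorem. The natural inclusion $S\to S\sqcup S_0$ makes the two resulting maps $\cU''\to\cV_p$ homotopic.

\emph{Step 2: the part $\cU_0\subset\cU$ with no other slots is a quasi-isomorphic subcomplex.} Suppose the set $I$ of other slots is non-empty. For each marking, every set $\Lambda$ in the cube contains the point $\rho_0=1$, $\rho_I=0$. By $(*)$ all maps in the cube are quasi-isomorphisms, so its total cofiber is acyclic. Moreover, by $(*)$ and the K\"unneth theorem, $S\mapsto\cU_0(S)$ is a diagram of quasi-isomorphisms. Its values, and hence its homotopy colimit, are equivalent to $C_\bullet(O,O\setminus p)\otimes\oo_{E_\alpha}^\vee$.

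\emph{Step 3: $\cU'\to\cU$ is surjective on homology.} Let $S$ be a second copy of $S_0$, occupied by one other slot $1$ with the same chart $\alpha$. Remove the points over $p$ at which slot $1$ does not have the chosen marking. Then $\Lambda=[0,\infty)^2\setminus\{0\}$. By $(*)$, the loci $\rho_0=0$ and $\rho_1=0$ both carry all the relative homology of this space. The first maps to $\cU'(S)$. The second maps quasi-isomorphically to $\cU_0(S)$ by deletion of slot $1$. Now apply Step 2.

By Steps 1 and 3, the map $\cU'\to\cU$ is both injective and surjective on homology. Hence $\cU_0\to\cU\to\cV_p$ is a quasi-isomorphism. This gives (ii). It also gives (i), because restriction to $b$ is a quasi-isomorphism on $\cU_0$ by Lemma \ref{l:trivial}.
\end{proof}

\begin{lemma}\label{l:cells}
Let $B$ be a point. The homology of $\cV^j_p/\cV^{j+1}_p$ is concentrated in degree $\delta-j$, where it is $\bigoplus_\sigma\oo_\sigma$, summed over the strata $\sigma\subset G_p$ of codimension $j$. The connecting maps are the cellular boundary maps. Let $I$ be any label with a regular marking of $p$ such that $\sigma\subset G_p^I$. Then the summand $\oo_\sigma$ is represented by the local orientation class of the closed stratum $\bar\sigma$ of $\Mbar_I$, placed at $\rho=1$ and stabilized in the free coordinates.
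\end{lemma}

\begin{proof}
By Proposition \ref{p:local}, we are computing the Borel--Moore homology of the codimension $j$ strata in a small conical neighborhood of $p$ in $O$. The stratification is semialgebraic in the coordinates $h$. Lemma \ref{l:G}(ii) and Theorem \ref{t:glue} therefore give the first two assertions, and the third when $I=\{\alpha\}$.

To compare $I$ and $\{\alpha\}$ with their disjoint union, it suffices to treat an inclusion $I_0\subset I$. Let $\Psi$ be the homeomorphism of Theorem \ref{t:glue}. For $\tau\in[0,1]$, consider the map sending $(g,e',y)\in\bar\sigma\times E_{I\setminus I_0}\times\R^\kappa$ to
\[
x=\Psi(g,\tau e',y),\qquad\rho_{I_0}=1,\quad\rho_{I\setminus I_0}=\tau,\qquad e_{I_0}=s_{I_0}(x),\quad e_{I\setminus I_0}=e'.
\]
Only the base point maps to a point over $p$. At $\tau=1$ this map gives the class defined by $I$. At $\tau=0$, after deletion of slots, it gives the stabilization of the class defined by $I_0$. The orientations agree by Theorem \ref{t:glue}.
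\end{proof}

\subsection{The complexes $V$ and the operads $P$}\label{s:complexes}

Let $\cJ(k)$ be the following category. An object is a word $w$ in the letters $1,\dots,k,*$ in which each numeral occurs exactly once. Writing $S_w$ for the set of positions of $*$, a morphism $w\to w'$ is an injection $S_w\to S_{w'}$. Substitution of words, with disjoint union of injections, makes $\cJ$ a strict operad in categories. Each $\cJ(k)$ is equivalent to $\I$, and $\mathfrak S_k$ acts freely on its objects. Let $\cJ^+(k)$ consist of the words containing $*$.

Let $\cK$ be the complex of sheaves of normalized Alexander--Spanier cochains on $B$. It is a resolution of $\Z$ with torsion-free stalks, it is functorial under pullback, and it equals $\Z$ when $B$ is a point. Its terms are modules over the soft sheaf of all $\Z$-valued functions, so their tensor products with arbitrary sheaves are soft. Define a simplicial complex of abelian groups, that is, a simplicial object in chain complexes, by
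\begin{equation}\label{e:V}
V(\gamma;\Gamma)_q=\hocolim_{w\in\cJ^+(k)}\ H^0\bigl(B;\cV(S_w)\otimes\cK^{\otimes S_w}\bigr)\otimes C^\bullet(\Delta^q)^{\otimes S_w}.
\end{equation}
Here $H^0(B;-)$ means global sections, taken termwise. An injection inserts the cochain $1$ in each new tensor factor. Define $V^\partial\subset V$ using $\cV^\partial$. Both are functorial under pullback, and both vanish if $\Mbar(\gamma;\Gamma)$ is empty.

Buildings can be concatenated in the following ways:
\begin{itemize}[topsep=2pt,itemsep=1pt]
\item attach a building in $Y^-$ to one output of a building in $Y^-$ or in $\cX$;
\item attach buildings in $\cX'$ to all outputs of a building in $\cX$, or of a building in the positive end of $\cX'$.
\end{itemize}
All the pieces lie over the same $b$. Take the disjoint union of the sets $S$ and of the labels. Markings of the pieces are markings of the whole, and the linearized operator of the whole is the direct sum of those of the pieces. So virtual $l$-simplices over $U$ concatenate to a virtual $l$-simplex over $U$.

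Combine this with the shuffle map, the tensor product of the cochain factors, and substitution in $\cJ$. We obtain chain maps such as
\[
V_\cX(\gamma;\Gamma)\otimes\bigotimes_iV_{\cX'}(\gamma_i;\Gamma_i)\longrightarrow V_{\cX\cX'}(\gamma;\Gamma_1\cdots\Gamma_k).
\]
No two cochains are ever multiplied. Consequently these maps are strictly associative, equivariant, and compatible with pullback. In particular, attaching a building in the middle level of $\cX\cX'$ first to the upper piece, or first to the lower pieces, gives the same chain. Products involving a building in an end lie in $V^\partial$.

Define $P_n(k)$ by the formula \eqref{e:V}, with $B=\Delta^n$ and $q=n$, and with the following changes. Replace virtual simplices by maps $U\times\Delta^l\to\R^S\times F(k)$, modulo those which miss $\{0\}\times F(k)$. Use all of $\cJ(k)$, allowing only constant families when $S=\varnothing$. Composition in $F$ makes $P_\bullet$ a simplicial dg operad.

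Radial contraction of $B$ and the K\"unneth theorem show that every term of this homotopy colimit receives a quasi-isomorphism from $C_\bullet(F(k))$. Thus there are quasi-isomorphisms of operads
\[
C_\bullet(F)\longleftarrow C_\bullet(F)\otimes C_\bullet(N\cJ)\longrightarrow P\longrightarrow P_n,
\]
where $N\cJ$ is the nerve. The bar filtration of $P(k)$ has quotients induced from complexes of free abelian groups, so $P$ is $\Sigma$-cofibrant. The vector $e$ and the domain map define equivariant chain maps
\begin{equation}\label{e:push}
V(\gamma;\Gamma)_n\longrightarrow P_n(k)\qquad(B=\Delta^n\text{ or a point}),
\end{equation}
which take concatenation to composition.

We will use the following fact several times. The functor $(\hocolim(-)\otimes\ell_\Gamma)_{\Aut\Gamma}$ preserves maps which are quasi-isomorphisms for each $S$. This follows from the bar filtration, since permutations act freely on words and $\ell_\Gamma$ is bounded below and free over $\prod\Z/d_{\gamma_i}$.

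\subsection{Operations}

Put
\[
\g(\gamma;\Gamma)=\Hom_{\Z/d_\gamma}\bigl(\ell_\gamma,(V(\gamma;\Gamma)\otimes\ell_\Gamma)_{\Aut\Gamma}\bigr),\qquad\g=\prod_{\gamma,[\Gamma]}\g(\gamma;\Gamma),
\]
and define $\g^\partial$ similarly. We call elements of $\g$ \emph{operations}, and write $\partial$ for the differential. Let $f'\bullet f$ be the result of applying $f$, then applying $f'$ to one output, summing over outputs, and concatenating. For $f'$ of degree zero, let $f'\circ f$ be the result of applying $f'$ to all outputs of $f$ and concatenating. The sums are finite by \S\ref{s:compact}.

Let $f$ have degree $\delta-j$. Restrict it to $b\in B$ and to a vertex of $\Delta^q$, and suppose that it then lies in codimension at least $j$, with $\partial f$ in codimension at least $j+1$. Localize at the $\Aut\Gamma$-orbit of $p\in\Mbar_b$, which is free by Lemma \ref{l:free}. Lemma \ref{l:cells} then gives \emph{coefficients}
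\[
f_{p,\sigma}:\oo_\gamma\to\oo_\sigma\otimes\oo_\Gamma
\]
for the strata $\sigma\subset G_p$ of codimension $j$.

\begin{definition}
An operation $f$ of degree $\delta$ is \emph{fundamental} if $\partial f\in\g^\partial$ and, for all $p$ and all $\sigma$ of codimension zero, $f_{p,\sigma}$ is the identity (in Setup II) or $\iota_v$ for the unique vertex $v$ (in Setup I).
\end{definition}

\begin{proposition}\label{p:global}
For each $q$, the homology of $\g/\g^\partial$ vanishes above degree $\delta$, and that of $\g^\partial$ vanishes above degree $\delta-1$. In these two degrees a homology class is determined by its coefficients. Fundamental operations exist.
\end{proposition}

\begin{proof}
We treat $\g/\g^\partial$, with $L=\Mbar/\Aut\Gamma$. The case of $\g^\partial$ is the same, with $L=\partial\Mbar/\Aut\Gamma$ and $\delta-1$ in place of $\delta$. For compact $K\subset L_b$ with preimage $\tilde K$, let $h^i(K)$ be the homology in degree $\delta-i$ of
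\[
\Bigl(\hocolim_{\cJ^+(k)}(\cV/\cV^\partial)(S_w)_{\tilde K}\otimes\ell_\Gamma\Bigr)_{\Aut\Gamma}.
\]
These groups have Mayer--Vietoris sequences. Since simplices are compact, they take decreasing intersections of compact sets to colimits.

By Theorem \ref{t:glue} and Lemma \ref{l:G}, the space $O$ of Proposition \ref{p:local} is an oriented manifold with boundary. So for a point $p$, the group $h^i(p)$ vanishes for $i\neq0$, and the orientation identifies $h^0(p)$ with $\oo_\gamma$ (after contraction with $ds_v$ in Setup I). Any one coefficient determines an element of $h^0(p)$.

\emph{Vanishing.} We claim that $h^i(K)=0$ for $i<0$. The space $L_b$ embeds locally in Euclidean space. Suppose first that $K$ lies in one such chart, and argue by induction on the dimension of an affine subspace containing $K$. Bisect $K$ by a hyperplane. By induction and Mayer--Vietoris, a non-zero class in $h^i(K)$ remains non-zero on one of the halves. Repeated bisection produces a point at which it is non-zero, which is impossible. Mayer--Vietoris for a finite cover gives the claim for all $K$.

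\emph{Local constancy.} The value at $p$ of a cycle of degree $\delta$ is locally constant on $L$, and not merely on $L_b$. Indeed, consider the family of orientation chains given by the product structure of $\Mbar_\alpha$ over $B$. By Proposition \ref{p:local}, the germ of our cycle is a multiple of this family, plus a boundary, plus boundary simplices, plus germs whose central simplices miss the points over $p$. Only finitely many germs occur. So this relation persists near $b$, and the last germs miss the points over a whole neighborhood of $p$ in $L$. By Theorem \ref{t:glue} and Lemma \ref{l:G}(iii), the family of orientation chains has the same value at all nearby points.

We thus have a map from $h^0(K)$ to the locally constant functions $K\to\oo_\gamma$. It is bijective when $K$ is a point. Both sides take decreasing intersections to colimits, and by the vanishing both satisfy the sheaf axiom for finite closed covers. So it is bijective for all $K$.

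\emph{Passage to $B$.} The complex $(V/V^\partial\otimes\ell_\Gamma)_{\Aut\Gamma}$ consists of the global sections of a complex of soft sheaves on $B$. The cochain factors in \eqref{e:V} do not change its stalk homology, which is $h^\bullet(L_b)$. Its homology sheaves therefore vanish above degree $\delta$. By local constancy and the properness of $L\to B$, the sheaf in degree $\delta$ is the pushforward of the constant sheaf $\oo_\gamma$ on $L$. As $B$ is compact and finite-dimensional, the hypercohomology spectral sequence converges. Hence the complex has no homology above degree $\delta$, and its homology in degree $\delta$ is $H^0(L;\oo_\gamma)$.

Finally, $\ell_\gamma$ is a free resolution. So $\g/\g^\partial$ has no homology above degree $\delta$, and in degree $\delta$ its $(\gamma;\Gamma)$ component is $\Hom_{\Z/d_\gamma}(\oo_\gamma,H^0(L;\oo_\gamma))$. The inclusion of constant functions is equivariant, and its representatives are the fundamental operations.
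\end{proof}

\begin{lemma}\label{l:rules}
Let $\m$, $\m^\pm$ be fundamental operations in Setup I, and let $\mu$, $\mu'$ be fundamental operations for $\cX$, $\cX'$. Then the expressions
\begin{equation}\label{e:master}
\partial\m+\m\bullet\m,\qquad\qquad\partial\mu+\m^-\bullet\mu-\mu\circ\m^+
\end{equation}
have vanishing coefficients along all boundary strata of codimension one. The coefficients of $\mu'\circ\mu$ in codimension zero are the identity. These statements hold for a single component $(\gamma;\Gamma)$ as soon as the components which enter it are fundamental.
\end{lemma}

\begin{proof}
We may restrict to a point of $B$. Each stratum $\sigma$ in question is, in exactly one way, a product of open strata for an upper piece and some lower pieces. We claim that the coefficient of the corresponding product of operations along $\sigma$ is the composite of the coefficients of its factors.

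Consider the finite set of all pieces into which buildings in the orbit of $p$ can be cut, with all numberings and markers. A product of simplices meets the points over $p$ only if each factor meets the points over this set. So concatenation descends to the complexes localized at this set, whose homology is a direct sum over its points.

Choose a numbering and markers for the outputs of the upper piece determined by $\sigma$. Passing to coinvariants accounts exactly for this choice. By Lemma \ref{l:free}, the lower pieces and their input markers are then determined. Choose a regular chart for each piece. Together these form a label for which $p$ is regular, and whose thickening is locally the product of the thickenings of the pieces. By Lemma \ref{l:cells}, the product of the orientation classes is the class of $\sigma$. Other ways of cutting $p$ contribute only to other strata. This proves the claim, and with it the assertion about $\mu'\circ\mu$.

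By Lemma \ref{l:cells}, $\partial$ acts on coefficients by contraction with the outward conormal. In Setup I, let $\sigma$ have upper vertex $v$ and lower vertex $v'$. The conormal is $ds_v-ds_{v'}$, so $\partial\m$ has coefficient $(\iota_v-\iota_{v'})\iota_v=-\iota_{v'}\iota_v$, whereas $\m\bullet\m$ has coefficient $\iota_{v'}\iota_v$. In Setup II, let $v$ be the symplectization vertex of $\sigma$. If it has level $0$, the conormal is $ds_v$, and both $\partial\mu$ and $\mu\circ\m^+$ have coefficient $\iota_v$. If it has level $N$, the conormal is $-ds_v$, and $\m^-\bullet\mu$ has coefficient $\iota_v$.
\end{proof}

\subsection{The spaces $\Theta$}\label{s:theta}

\begin{definition}
Let $\Theta(Y)_q$ be the set of fundamental operations $\m\in\g_q$ for which the first expression in \eqref{e:master} vanishes. Given vertices $\theta^\pm=\m^\pm$, let $\Theta(\cX)_q$ be the set of fundamental operations $\mu\in\g_q$ for which the second vanishes. We call these conditions the \emph{master equations}.
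\end{definition}

\begin{proposition}\label{p:contractible}
The simplicial sets $\Theta(Y)$ and $\Theta(\cX)$ are contractible Kan complexes.
\end{proposition}

\begin{proof}
List the pairs $(\gamma,[\Gamma])$ with non-empty moduli space in order of increasing $a(\gamma)$, and for fixed $\gamma$ in decreasing order for $\prec$. Each pair has finitely many predecessors. By \eqref{e:order}, the master equation for a component $f$ has the form $\partial f+c=0$, where $c\in\g^\partial(\gamma;\Gamma)$ involves only earlier components. So $\Theta$ is the limit of a tower of simplicial sets of partial solutions, starting from a point. We show that each step of the tower is a trivial Kan fibration.

Fix a $q$-simplex of partial solutions. The earlier master equations and associativity give $\partial c=0$. In this computation, the terms in which odd operations are applied to two different outputs cancel in pairs. Choose a fundamental $f_0$. Then $\partial f_0+c$ is a cycle in $\g^\partial$ of degree $\delta-1$, and its coefficients vanish by Lemma \ref{l:rules}. By Proposition \ref{p:global} it equals $\partial f_1$ for some $f_1\in\g^\partial$. Then $f=f_0-f_1$ is a fundamental solution.

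Two solutions differ by a cycle of degree $\delta$ with zero coefficients. By Proposition \ref{p:global}, these cycles are exactly the boundaries. So our step of the tower is a principal bundle for the simplicial abelian group $H$ of boundaries of degree $\delta$. Writing $\g_{(i)}$ for the simplicial abelian group of elements of $\g(\gamma;\Gamma)$ of degree $i$, the same proposition gives an exact sequence
\[
\cdots\to\g_{(\delta+2)}\to\g_{(\delta+1)}\to H\to0.
\]
The simplicial abelian group $q\mapsto C^j(\Delta^q)$ is degreewise free, and it is contractible because cochains on $\partial\Delta^q$ extend to $\Delta^q$. Its tensor product with any simplicial abelian group is therefore contractible. Since $S_w$ is non-empty in \eqref{e:V}, each $\g_{(i)}$ is a product of sums of such tensor products, and so it is contractible. Dimension shifting along the exact sequence shows that $H$ is contractible. A principal bundle for a contractible group is a trivial Kan fibration.
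\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (i) is Proposition \ref{p:contractible}, together with the functoriality of $V$.

Apply \eqref{e:push} to $\m$ and $\mu$. This gives equivariant maps from the generators $\ell_\gamma$ to the algebras \eqref{e:A}. Extend the first to a derivation and add $\partial$ to obtain $D$. Extend the second to an algebra map $\Phi_\mu$. On generators, the master equations say that $D^2=0$ and $D\Phi_\mu=\Phi_\mu D$. This proves (ii).

For (iii), use the operation $\mu'\circ\mu$. Expand $\partial(\mu'\circ\mu)$ by the master equations for $\mu$ and $\mu'$. Two terms contain the operation of the middle level. They have opposite signs, and they are equal as chains by associativity. What remains is the master equation for $\cX\cX'$. Hence $\mu'\circ\mu$ is fundamental, by Lemma \ref{l:rules}. Associativity and the formula for $\Phi$ follow from \S\ref{s:complexes}.

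The first statement of (iv) holds because $V(\gamma;\Gamma)=0$ for an empty moduli space. For the second, the regular part modulo $\Aut\Gamma$ is a closed manifold. Its fundamental cycle, with the empty label and one free coordinate, has the fundamental coefficients by Lemma \ref{l:cells}. The proof of Proposition \ref{p:global} shows that these determine the homology class.

For (v), filter \eqref{e:A} by $\prec$, under which each tuple has finitely many predecessors. By \eqref{e:order}, $D$ induces $\partial$ on the associated graded. There $A(Y)\to A_n(Y)$ is a quasi-isomorphism by the last paragraph of \S\ref{s:complexes}.

For the trivial cobordism, the argument for \eqref{e:order} shows that $\Phi_\mu$ preserves the filtration, and that only the components $\mu(\gamma;\gamma)$ contribute to its associated graded. The space $\Mbar(\gamma;\gamma)$ consists of the trivial cylinder with its $d_\gamma$ choices of output marker. It is regular \cite[Lemma 2.40]{P19}, and the domain map identifies it with $\Z/d_\gamma\subset F(1)$. So the identity of $\ell_\gamma=\Z[\Z/d_\gamma]\otimes_{\Z/d_\gamma}\ell_\gamma$, stabilized once, is a fundamental element of $\g(\gamma;\gamma)$. By Proposition \ref{p:global}, it differs from $\mu(\gamma;\gamma)$ by a boundary.

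The image of $\mu(\gamma;\gamma)$ under \eqref{e:push} is therefore equivariantly homotopic to the inclusion of generators. Thus the graded map is homotopic to the identity on $P(k)\otimes_{\prod\Z/d_{\gamma_i}}\ell_\Gamma$. The bar filtration shows that this complex is cofibrant over the group of permutations preserving $\Gamma$. So the graded map is a quasi-isomorphism on coinvariants as well.
\end{proof}

\subsection{Comparison with Pardon's virtual counts}\label{s:compare}

\begin{proof}[Proof of Theorem \ref{t:compare}]
\emph{Step 1: a rational variant.} In \S\ref{s:complexes}, tensor with $\Q$, replace the homotopy colimits by colimits over $\I$, and replace $F$ by the one-point operad. We may now allow thickened buildings to have nodes, as \cite{P19} does. This changes nothing near $\{e=0\}$.

The colimit over $\I$ is a sequential colimit of coinvariants of symmetric groups. Over $\Q$ it is therefore exact, and it agrees with the homotopy colimit. The operads $P_n$ become commutative dg algebras with homology $\Q$. The one with $n=0$ acts on all our complexes, by crossing with chains in free coordinates. Invert its degree zero cycles which are homologous to $1$. This is exact and does not change homology. Call the resulting complexes $\bar V$ and the resulting algebras $\Bbbk_n$, with $\Bbbk=\Bbbk_0$.

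Propositions \ref{p:global} and \ref{p:contractible} and Theorems \ref{t:main} and \ref{t:functor} hold for this variant, with the same proofs. We may also let each object use its own projective resolutions of the $\oo_\gamma\otimes\Q$, for instance $\oo_\gamma\otimes\Q$ itself. We obtain spaces $\bar\Theta$ and a functor $\bar{\mathbf A}$ to commutative dg algebras.

The map $V\to\bar V$ sends $\Theta$ to $\bar\Theta$, and it exhibits $\bar A(Y,\theta)$ as the base change of $A(Y,\theta)$ along $P\to\Bbbk$. The algebra $A(Y,\theta)$ is built by attaching free generators, ordered by action and then by degree, so this base change is the derived one. Hence $\bar{\mathbf A}$ is the base change of $\mathbf A$. It remains to compare $\bar{\mathbf A}$ with \cite{P19}.

\emph{Step 2: Pardon's choices define vertices of $\bar\Theta$.} We recall his complexes \cite[\S4.2]{P16}. For a finite atlas $A$ on $X$ and $I\subset J\subset A$, let $X_{I,J,A}$ be the space of $(e,t,x)\in E_A\times[0,\infty)^I\times X_J$ such that $s_\alpha(x)=t_\alpha e_\alpha$ for $\alpha\in J$ and $x$ is regular for $\supp t$. Here $t_\alpha=0$ for $\alpha\notin I$. The virtual cochain complex is a homotopy colimit, over $I\subset J$, of invariant chains on $X_{I,J,A}$ relative to $\{e\neq0\}$, twisted by $\oo_{E_A}^\vee$. Enlarging $A$ is multiplication by fundamental cycles $[E_\alpha]$. The $\mathcal S$-module $C_{\mathrm{vir}}$ of \cite[Definition 4.19]{P19} is a further homotopy colimit over strata.

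A simplex of $X_{I,J,A}$ is a virtual simplex whose slots are the $\alpha\in I$ with $E_\alpha\neq0$, once the outputs of their sub-buildings are numbered. Average over these numberings, and divide by $\prod_{\alpha\in A}[E_\alpha]$, which is invertible in $\Bbbk$. The resulting maps to $\bar V$ commute strictly with changes of $I$, $J$, $A$ and the stratum, and with products. Sending the higher simplices of the homotopy colimits to zero gives a map of $\mathcal S$-modules $C_{\mathrm{vir}}\to\bar V$. The same recipe gives a map $C_\bullet(E)\to\Bbbk$, compatible with pushforward.

A choice $\theta$ in \cite[Definition 4.32]{P19}, for a symplectization or a cobordism, consists of maps of $\mathcal S$-modules
\[
w:\Q[\mathcal S]\to C_{\mathrm{vir}},\qquad\tilde w:\Q[\mathcal S]\to C^{\mathrm{cof}}_\bullet(E),\qquad p_*:C^{\mathrm{cof}}_\bullet(E)\to\Q.
\]
The map $\tilde w$ lifts the pushforward of $w$ to $C_\bullet(E)$, and the virtual counts are $p_*\tilde w$. Sum the generators of $\Q[\mathcal S]$ given by one-vertex trees, with the weights $1/|\Aut|$ of \cite[\S1.2]{P19}. The image of this sum under any map of $\mathcal S$-modules satisfies the master equation; compare \cite[Remark 4.15]{P19}. So $w$ gives a solution with values in $\bar V$.

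This solution is fundamental. By the condition in \cite[Lemma 4.31]{P19}, $w$ represents the function $1$. By \cite[Lemma 4.3.2]{P16}, this means that near $p$ it represents the orientation class of a regular thickening, divided by the number of its sheets over $p$. By Lemma \ref{l:cells}, each sheet contributes the same class. The weights $1/|\Aut|$ cancel the sum over an orbit in the coinvariants.

\emph{Step 3: comparison of the algebras.} There are two maps of $\mathcal S$-modules $f_0,f_1:C^{\mathrm{cof}}_\bullet(E)\to\Bbbk$, namely $p_*$ and the map through $C_\bullet(E)$. They agree on homology. The solution $f_0\tilde w$ defines $CC_\bullet\otimes\Bbbk$ and Pardon's cobordism maps. The solution $f_1\tilde w$ defines $\bar A$ and its cobordism maps, at the vertices of Step 2.

We construct a map of $\mathcal S$-modules to $\Bbbk[\tau,d\tau]$ which restricts to $f_0$ and $f_1$ at $\tau=0$ and $\tau=1$, by induction on trees $T$. By cofibrancy \cite[Definitions 4.24 and 4.28]{P19}, the map is determined on non-maximal trees. For maximal $T$ we must extend it from a subcomplex $C'$ to $C=C^{\mathrm{cof}}_\bullet(E)(T)$. The obstruction lies in $\Hom(H_0(C/C'),\Q)$. Since $H_{-1}(C')=0$ by \cite[Lemma 4.29]{P19}, this group injects into $\Hom(H_0(C),\Q)$, where the obstruction is $f_1-f_0=0$. Average over $\Aut(T)$. The induction lets us choose the homotopies for contact manifolds first, and then extend them to any cobordism.

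Composing with $\tilde w$ gives a differential on $CC_\bullet\otimes\Bbbk[\tau,d\tau]$, together with cobordism maps. Evaluation at $\tau=0$ and $\tau=1$ maps this algebra to $CC_\bullet\otimes\Bbbk$ and to $\bar A$. These maps commute with cobordism maps, and they are quasi-isomorphisms by the filtration $\prec$.
\end{proof}

\section{Gluing}\label{s:gluing}

\begin{proof}[Proof of Theorem \ref{t:glue}]
For the four setups of \cite{P19}, with $G_p^I$ the closure of a stratum, this is \cite[Theorems 3.31 and 3.32]{P19}. The proof in \cite[\S5]{P19} never differentiates with respect to the gluing parameter $g$. It solves one equation for each $g$, with estimates which are uniform near the base point, and then proves continuity in $g$. It uses only the following three properties of the parameter space, which we check for $G=G_p^I$.

\begin{enumerate}[label=(G\arabic*)]
\item \emph{The space $G$ is locally compact Hausdorff. The lengths $g_e=-\log h_e$ are continuous on $G$ and infinite at the base point.}

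This holds because $G$ is closed in the product of a compact neighborhood of $b$ with an orthant.

\item \emph{The target for the parameter $g$ is obtained by joining the targets of $p$ along each edge $e$, with translation $g_e$. In these coordinates the almost complex structure, the $D_{\alpha_i}$ and the $\nu_{\alpha_i}$ depend continuously on $g$ in $C^\infty$. Outside fixed compact sets they are $\R$-invariant and independent of $g$. The thickened equation is defined on every glued domain.}

The relations \eqref{e:relation} say that the translations along any path through the $j$th neck add up to $t_j(b')$, so the joined targets are those of $\cX_{b'}$. Necks which are finite at $b$ are identified with their nearby deformations by a continuous family of diffeomorphisms, the identity on the remaining ends. The conditions on the data hold by the definitions of families and charts. The last condition is the definition of $G_p^I$.

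\item \emph{Choose an auxiliary point $q'_v$ on the domain of each symplectization vertex, as in \cite[\S5.1.2]{P19}. For every marked building close to $p$ there is a unique $g\in G$ near the base point for which each $q'_v$ maps to height zero in the target of $v$.}

The building determines $b'$. The heights of the images of the $q'_v$ then determine the $h_e$ and $h_v$, a distance between different components of the target being infinite. Additivity of distances gives \eqref{e:relation}. Persistence of the markings gives $g\in G_p^I$.
\end{enumerate}

We now go through the proof, indicating where each property enters. By (G2), the preglued map $u_g$ and the nonlinear operator $\mathcal F_g$ of \cite[\S\S5.1--5.2]{P19} are defined for all $g\in G$ near the base point. Let $D_g$ be the derivative of $\mathcal F_g$ at zero. The uniform Lipschitz bound on the derivative of $\mathcal F_g$ \cite[Proposition 5.6]{P19}, and the uniform bounds on the maps comparing $D_g$ with $D_0$ \cite[Lemma 5.7]{P19}, depend only on local $C^k$ bounds for $u_g$ and the data. These are supplied by (G2).

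The error terms in $\mathcal F_g(0)$ and in the comparison of $D_g$ with $D_0$ \cite[Lemmas 5.5 and 5.8]{P19} are of two kinds. Those supported in the neck of an edge $e$ decay exponentially in $g_e$, whatever the other lengths may be. Those supported in a fixed compact set tend to zero with the $C^k$ distance of the data, and of the marked domains, from their values at the base point. By (G1) and (G2), both kinds tend to zero.

As in \cite[\S5.2]{P19}, we obtain uniformly bounded right inverses of $D_g$ whose images have zero $E_{I\setminus I_0}$ component, together with isomorphisms $\ker D_0\to\ker D_g$. Newton iteration then defines a map $G\times\ker D_0\to\Mbar_I$ near the base point. It lands in the regular locus, and it commutes with the maps to $B$, to $E_{I\setminus I_0}$, and to the set of types. By $I_0$-regularity, $\ker D_0\cong E_{I\setminus I_0}\times\R^\kappa$.

The proof of continuity \cite[Lemma 5.11]{P19} repeats the pregluing estimate at an arbitrary parameter, so it again uses only (G1) and (G2). The proof of local bijectivity \cite[Lemma 5.12]{P19} first recovers $g$ from a nearby building, which is (G3). It then applies a priori estimates in each neck, and the implicit function theorem for that fixed $g$. Local compactness makes the map a local homeomorphism. Finally, the comparison of orientations in \cite[\S5.4]{P19} concerns one fixed $g$, and so it is unchanged.
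\end{proof}

\end{document}
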